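# The order of the power saving for Kloosterman sums in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the best power saving for the long-element Kloosterman sum of a Chevalley group has order exactly $1/h$, where $h$ is the Coxeter number. For classical groups it lies between $1/(2h)$ and $2/(h+2)$. Our bound for $\mathrm{SL}_n$ extends those of Weil and Stevens to every $n$. For $\mathrm{Sp}_4$ and moduli prime to $6$, the optimal exponent is $31/42$. We also prove a power saving for every Weyl element of every Chevalley group and all moduli.

## 1. Introduction

Let $G$ be a simply connected simple Chevalley group of rank $r$. Fix a maximal torus $T$, opposite unipotent subgroups $U,U^-$, simple roots $\alpha_i$, and root subgroups $x_i,y_i$ for $\pm\alpha_i$. Lift each $w$ in the Weyl group $W$ to $\bar w$ using a reduced word and $\bar s_i=x_i(-1)y_i(1)x_i(-1)$. Let $w_0$ be the long element, and put $U_w=U\cap w^{-1}U^-w$. For $u\in U$, let $u_i$ be its $\alpha_i$-coordinate.

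For $m,m'\in(\mathbb Z\setminus0)^r$ and $c\in\mathbb N^r$, put $t_c=\prod\alpha_i^\vee(c_i)^{-1}$ and
$$S_w(m,m';c)=\sum_{(u,u')}\exp\Big(2\pi i\sum_j(m_ju_j+m'_ju'_j)\Big).$$
The sum is over $(u,u')\in U(\mathbb Z)\backslash U(\mathbb Q)\times U_w(\mathbb Q)/U_w(\mathbb Z)$ with $ut_c\bar wu'\in G(\mathbb Z)$. Write
$$C=c_1\cdots c_r,\qquad M=\Big(\prod m_im_i',\,C^\infty\Big).$$
Let $N=rh/2$ be the number of positive roots. Let $R=\langle\rho,2\rho^\vee\rangle$ be the sum of the heights of the positive coroots.

### Previous results

The trivial bound $S_w\ll C^{1+\varepsilon}$ is due to Dąbrowski and Reeder [DR]. For $M=1$ the main improvements are these.

* Weil's bound for $\mathrm{SL}_2$ is $C^{1/2+\varepsilon}$. Stevens [Ste] proved $S_{w_0}\ll C^{1+\varepsilon}\operatorname{lcm}(c_1,c_2)^{-1/2}$ for $\mathrm{SL}_3$. Dąbrowski and Fisher [DF] refined this by stationary phase.
* Man [Ma] treated all Weyl elements of $\mathrm{Sp}_4$. His bound gives $S_{w_0}\ll C^{7/8+\varepsilon}$, and he expected square-root cancellation. Mujdei [Mu] treated some short elements of orthogonal groups.
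* Blomer and Man [BM] obtained a power saving for $w_0$ on $\mathrm{SL}_n$. Linn [Li] proved $S_w\ll C^{1-1/(4\ell(w))+\varepsilon}$ for all admissible $w$. For $w_0$ this saves $1/(2n(n-1))$. He reports numerical evidence that his method cannot beat the order $n^{-2}$.
* Cai, Chai, Liu and Yang [CCLY], building on [CLYY], obtained a power saving for $w_0$ on every split group over a fixed $p$-adic field, at any level. Their constants may depend on $p$.

### New results

Implied constants depend only on $G$ and $\varepsilon$ unless indicated.

**Theorem 1.** *Let $G$ be classical. Put $\kappa=1/2$ in type $A$ and $\kappa=1/4$ in types $B,C,D$. Then*
$$S_{w_0}(m,m';c)\ll M^{r/4+\varepsilon}\,\frac{C^{1+\varepsilon}}{\operatorname{lcm}(c_1,\dots,c_r)^{\kappa}}.$$
*In all four types we also have $S_{w_0}(m,m';c)\ll M^{r/4+\varepsilon}C^{1-1/(2h)+\varepsilon}$.*

**Theorem 2.** *Let $G$ be arbitrary and let $p$ be a sufficiently large prime. Suppose that $S_{w_0}(m,\mathbf 1;c)\ll_p C^{1-\delta}$ whenever the $c_i$ are powers of $p$ and the $m_i$ are prime to $p$. Then*
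$$\delta\le \frac N{2R}\le\frac2{h+2}.$$

So square-root cancellation fails for every $G$ of rank at least $2$. For $\mathrm{Sp}_4$ we find the exact exponent.

**Theorem 3.** *Let $G=\mathrm{Sp}_4$, with $\alpha_1$ the long simple root. If $(C,6)=1$, then*
$$S_{w_0}(m,m';c)\ll M^{11/21+\varepsilon}C^{31/42+\varepsilon}.$$
*The exponent $31/42$ is optimal. For every prime $p\ge5$, as $k\to\infty$,*
$$S_{w_0}\big((16,-27),(1,1);(p^{24k},p^{18k})\big)\sim2p^{31k}.$$

**Theorem 4.** *For every $G$ and every $w\in W$,*
$$S_w(m,m';c)\ll M^{1/21+\varepsilon}C^{1-1/(21R)+\varepsilon}.$$

Let $\delta(G)$ be the supremum of those $\delta$ for which $S_{w_0}\ll_\delta C^{1-\delta}$ whenever $M=1$. Theorems 1 and 2 give
$$\frac1{2h}\le\delta(G)\le\frac2{h+2}\quad(G\text{ classical}),\qquad \frac1{2(n-1)}\le\delta(\mathrm{SL}_n)\le\frac3{2(n+1)}.$$
With Theorem 4 for the five exceptional groups, **$\delta(G)\asymp1/h$ for all $G$.**

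We do not determine $\delta(G)$ exactly in general. We also make no claim of sharpness in Theorem 4, whose exponent in type $A$ is weaker than Linn's.

### Method

Our starting point is an exact formula for $S_{w_0}$ as an alternating sum of integrals of the Berenstein–Kazhdan potential [BK]. It is a $p$-adic counterpart of the Givental–Rietsch formula for real Whittaker functions; see [GLO, La, Ch], and [FF] for finite fields.

For classical groups these integrals satisfy a recursion modelled on Stade's [Sta]. It lets us apply Weil's bound in about half of the $N$ variables. Theorem 4 uses Stevens' torus action and, like [CCLY], an average over characters. Theorem 2 is a duality argument with a variant of Howe vectors.

## 2. Local notation

The sum $S_w$ is a product of local sums over the primes $p\mid C$. These do not change when $G$ is replaced by its adjoint group. From now on $G$ is adjoint, so the $\alpha_i$ are coordinates on $T$.

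Fix $p$ and identify groups with their $\mathbb Q_p$-points. Put $O=\mathbb Z_p$, $K=G(O)$, $B^-=TU^-$ and $\log=\log_p$. Let $\psi$ be the standard character of $\mathbb Q_p/O$, and put $\psi(u)=\psi(\sum u_i)$ for $u\in U$.

For $t\in T$ define the coweight $H(t)$ by $|\alpha(t)|=p^{\langle\alpha,H(t)\rangle}$. Put $C(t)=p^{\langle\rho,H(t)\rangle}$, so that $C(t)^2$ is the modulus character. The local sum is
$$\mathrm{Kl}_w(m,m';t)=\sum_{(u,u')\in X_w(t)}\psi\Big(\sum_i(m_iu_i+m_i'u_i')\Big),$$
where
$$X_w(t)=\{(u,u')\in U(O)\backslash U\times U_w/U_w(O):ut\bar wu'\in K\}.$$
We drop the index $w_0$. By [DR], $X_w(t)$ is empty unless $H(t)$ is a sum of positive coroots, and then
$$\#X_w(t)\ll(1+\log C(t))^NC(t).\tag{2.1}$$

Outside Section 6, local implied constants are independent of $p$. Hence local factors $O\big((1+\operatorname{ord}_p MC)^{O(1)}\big)$ multiply to $O((MC)^\varepsilon)$.

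Write $\mathbb E$ for a mean value, and put $\mathcal K(A,B)=\mathbb E_{y\in O^\times}\psi(Ay+B/y)$. We use two estimates repeatedly:
$$\mathcal K(A,B)\ll\max(1,|A|,|B|)^{-1/2},\tag{2.2}$$
$$\mathbb E_{y\in O^\times}|Ay+B|^{-1/2}\ll\max(|A|,|B|)^{-1/2}.\tag{2.3}$$
The first is Weil's bound. The second holds because $|Ay+B|\le p^{-j}\max(|A|,|B|)$ has probability $O(p^{-j})$.

## 3. An exact formula

### Coordinates

Fix a reduced word $(i_1,\dots,i_N)$ for $w_0$, and put $\gamma_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Lusztig's parametrization
$$u=x_{i_N}(a_N)\cdots x_{i_1}(a_1)$$
is an open embedding $\mathbb G_m^N\to U$ [BZ]. The Haar measure with $\operatorname{vol}U(O)=1$ is (see [GLO, Ch])
$$du=\prod_k|a_k|^{\langle\rho,\gamma_k^\vee\rangle}\,d^\times a,\qquad d^\times a=\prod_k\frac{da_k}{|a_k|}.\tag{3.1}$$

Apply the identity $x_i(a)=y_i(1/a)\alpha_i^\vee(a)\bar s_i^{-1}y_i(1/a)$ to the factors of $u$ from left to right. At each step, the $y_i$-component standing to the left of $\bar s_i^{-1}$ can be moved to the far left. It stays in $U^-$ because the word is reduced. This gives
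$$u\in U^-\,\bar w_0^{-1}\prod_k\gamma_k^\vee(a_k)^{-1}\cdot y$$
for a unique $y\in U^-$, whose $(-\alpha_{i_1})$-coordinate is $1/a_1$.

Let $\vartheta_i(u)$ be the $(-\alpha_i)$-coordinate of $y$. Since $y$ depends only on $u$, we have:

> $\vartheta_i(u)$ is the reciprocal of the first coordinate of $u$ in any reduced word beginning with $i$.

For $\tau\in T$ put $q_i=\alpha_i(\tau)$ and
$$\Phi_\tau(a)=\sum_ka_k+\sum_iq_i\vartheta_i(u).$$
Define $i^*$ by $\alpha_{i^*}=-w_0\alpha_i$, so that $\bar w_0^{-1}y_i(b)\bar w_0=x_{i^*}(-b)$. The unique $u'\in U$ with $u\tau\bar w_0u'\in B^-$ is $u'=(\tau\bar w_0)^{-1}y^{-1}\tau\bar w_0$. It satisfies
$$u\tau\bar w_0u'\in U^-s,\qquad s=\bar w_0^{-1}\tau\prod_k\gamma_k^\vee(a_k)^{-1}\bar w_0,\qquad\psi(u)\psi(u')=\psi(\Phi_\tau(a)).\tag{3.2}$$

For $d\in\mathbb Z^N$ and a coweight $\xi$, define
$$I_d(\tau)=\int_{|a_k|=p^{d_k}}\psi(\Phi_\tau(a))\,d^\times a,\qquad J_\xi(\tau)=\sum_{\sum d_k\gamma_k^\vee=H(\tau)-\xi}I_d(\tau).$$
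Trivially $|I_d|\le1$.

### The formula

**Proposition 5.**

(i) *We have $I_d(\tau)\ll p^{-\frac12\max_kd_k}$, and the series $J_\xi(\tau)$ converges absolutely. If all its terms are $O(p^{-\beta})$, then*
$$J_\xi(\tau)\ll(1+|\beta|+\|H(\tau)-\xi\|)^Np^{-\beta}.$$

(ii) *We have $J_{w\xi}=J_\xi$ for all $w\in W$.*

(iii) *Let $m,m'\in(O\setminus0)^r$. Put $\mu=\sum\operatorname{ord}(m_i)\omega_i^\vee$, and define $\mu'$ likewise. Define $\tau$ by $\alpha_i(\tau)=m_im'_{i^*}\alpha_i(t)$, so that $H(\tau)=H(t)-\mu+w_0\mu'$. Then*
$$\mathrm{Kl}(m,m';t)=C(t)\sum_{w\in W}\operatorname{sgn}(w)\,J_{\mu'+\rho^\vee-w(\mu+\rho^\vee)}(\tau).$$

*Proof.* (i) Conjugating $u$ by $T(O)$ preserves each domain of integration. It multiplies $u_i$ and $\vartheta_i$ by mutually inverse units. So we may replace the integrand by its average $\prod_i\mathcal K(u_i,q_i\vartheta_i)$. Since $u_i=\sum_{i_k=i}a_k$, estimates (2.2) and (2.3) give
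$$\int_{|a_k|=p^{d_k}}\prod_i|\mathcal K(u_i,q_i\vartheta_i)|\,d^\times a\ll p^{-\frac12\max d_k}.\tag{3.3}$$
In the series $J_\xi$, the positive linear form $\sum d_k\langle\rho,\gamma_k^\vee\rangle$ is fixed. Hence only $O((1+|D|+\|H(\tau)-\xi\|)^N)$ terms have $\max d_k\le D$. This gives convergence. Splitting the series at $D=2\beta$ gives the last assertion.

(ii) For a unitary unramified character $\chi$ of $T$, let $\pi_\chi$ be the space of smooth functions on $G$ with
$$f(u^-sg)=\chi(s)C(s)^{-1}f(g).$$
Put $U_l=\rho^\vee(p)^{-l}U(O)\rho^\vee(p)^l$ and $f^l(g)=\int_{U_l}f(gu)\psi(u)\,du$. We use three results of Casselman and Shalika [CS, §§2, 5].

* The Jacquet integral $\mathcal W_f(g)=\int_{U_l}f(ug)\psi(u)\,du$ is independent of $l$ for large $l$.
* For large $l$, the function $f^l$ is supported in $B^-U_l$.
* A suitable spherical vector has Whittaker function $\mathcal W_\chi(\nu(p))=p^{-\langle\rho,\nu\rangle}\operatorname{ch}_\nu(\chi)$ for dominant $\nu$, and $0$ otherwise. Here $\operatorname{ch}_\nu$ is the Weyl character of the dual group.

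In the first two statements, "large" depends on $g$ and on the level of $f$, but not on $\chi$.

Take $l$ large, and $l'$ large in terms of $l$. By (3.1) and (3.2),
$$\int_{U_l}\mathcal W_f(\tau\bar w_0u')\psi(u')\,du'=\int_{U_{l'}}f^l(u\tau\bar w_0)\psi(u)\,du=\mathcal W_f(1)\,C(\tau)\,P_{l,l'}(\chi),\tag{3.4}$$
where
$$P_{l,l'}(\chi)=\int_{u\in U_{l'},\ u'\in U_l}\chi(s)\,\psi(\Phi_\tau(a))\,d^\times a.$$
On this domain $s$ stays in a compact set, so $P_{l,l'}$ is a Laurent polynomial in $\chi$. Taking $f$ spherical in (3.4) shows that it is $W$-invariant.

Write $\chi^\nu=\chi(\nu(p))$. On the domain defining $J_\xi$ we have $\chi(s)=\chi^{-w_0\xi}$. The truncation by $U_l$ and $U_{l'}$ is $T(O)$-invariant, so we may average as in (i). By (3.3) and dominated convergence, the coefficient of $\chi^{-w_0\xi}$ in $P_{l,l'}$ tends to $J_\xi(\tau)$ as $l,l'\to\infty$. This proves (ii).

(iii) Let $\tilde m,\tilde m'\in T$ have coordinates $m_i,m_i'$. Put
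$$V(g)=\int_U1_K(\tilde m^{-1}ug)\psi(u)\,du.$$
Conjugating the two unipotent variables gives
$$\mathrm{Kl}(m,m';t)=C(\tilde m\tilde m')^{-2}\int_UV(\tau\bar w_0u'\tilde m')\psi(u')\,du',$$
and the integrand has compact support.

The function $V$ is supported on $U\tilde mK$, and $V(\tilde m)=C(\tilde m)^2$. Weyl characters are orthonormal for the Sato–Tate measure $d_{ST}\chi$, so
$$V=C(\tilde m)\int\overline{\operatorname{ch}_\mu(\chi)}\,\mathcal W_\chi\,d_{ST}\chi.$$
Apply (3.4) to the $\tilde m'$-translate of the spherical vector. Since $C(\tau)=C(t\tilde m\tilde m')$, we obtain
$$\mathrm{Kl}(m,m';t)=C(t)\int\overline{\operatorname{ch}_\mu}\,\operatorname{ch}_{\mu'}P_{l,l'}\,d_{ST}\chi.$$
The Weyl denominators cancel against the Sato–Tate density. Expand the two numerators, let $l,l'\to\infty$, and use (ii). ∎

## 4. Proof of Theorem 1

### The recursion

We compute $\vartheta_i$ by braid moves. Commuting letters simply exchange their coordinates. The other two rules are as follows [BZ]; they can be checked by multiplying matrices of size $3$ and $4$. In each rule, $x^\flat$ is the first coordinate of the new segment.

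* If $(j,i,j)$, with coordinates $(a,b,x)$, is replaced by $(i,j,i)$, then
$$\frac1{x^\flat}=\frac1b+\frac ab\cdot\frac1x.$$
* If $(j,i,j,i)$, with coordinates $(a,c,b,x)$, is replaced by $(i,j,i,j)$, then
$$\frac1{x^\flat}=\frac{(1+a/b)^\eta}c+\Big(\frac ab\Big)^\eta\frac1x,\qquad\eta=-\langle\alpha_i,\alpha_j^\vee\rangle.$$

Use Bourbaki's numbering and standard coordinates, and write $H(\tau)=\lambda=\sum\lambda_ie_i$.

**Types $A,B,C$.** Begin the word with $(1,\dots,r-1,r,r-1,\dots,1)$, with coordinates $(a_1,\dots,a_r,b_{r-1},\dots,b_1)$. Continue recursively with the subsystem on the nodes $2,\dots,r-1$ in type $A$, and on $2,\dots,r$ in types $B,C$. Primes refer to this subsystem.

Put $z_i=a_i/b_i$ and $z_0=0$. Put $\eta=2$ in type $C$ and $\eta=1$ otherwise. We have $\vartheta_1=1/a_1$.

For $2\le i<r$, move a letter $i$ from the start of the subsystem's word to the front. This uses the move $(i,i-1,i)\to(i-1,i,i-1)$ and then its inverse. The letter $r$ needs one move. The result is
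$$\vartheta_i=\frac{1+z_{i-1}}{a_i}+\frac{z_{i-1}}{z_i}\vartheta_i',\qquad \vartheta_r=\frac{(1+z_{r-1})^\eta}{a_r}+z_{r-1}^\eta\vartheta_r',\tag{4.1}$$
where $\vartheta'_r=0$ in type $A$. Therefore
$$\Phi_\tau=\sum_{i<r}\Big[a_i\Big(1+\frac1{z_i}\Big)+\frac{q_i(1+z_{i-1})}{a_i}\Big]+\Big[a_r+\frac{q_r(1+z_{r-1})^\eta}{a_r}\Big]+\Phi'_{\tau'}.\tag{4.2}$$
Here $\tau'$ depends only on $\tau$ and the $z_i$, and
$$\lambda_i'=\lambda_i+\log|z_{i-1}|\qquad(2\le i\le r).\tag{4.3}$$

Once the $z_i$ are fixed, the $a_i$ separate, and each bracket yields a factor $\mathcal K(A,B)$. By (2.2) this factor is $O(|AB|^{-1/4})$. For the last bracket in type $C$ we use $O(|AB|^{-1/8})$ instead. The product of these bounds is
$$p^{-\ell/4}\prod_{i<r}\Big|\frac{(1+z_i)^2}{z_i}\Big|^{-1/4},$$
where $\ell=\lambda_1-\lambda_{r+1}$ in type $A$ and $\ell=\lambda_1$ in types $B,C$.

By (2.3), the mean of the $i$-th factor is $O(p^{-|\log|z_i||/4})$. Hence
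$$I_d(\tau)\ll p^{-\frac14\left(\ell+\sum_{i=2}^r|\lambda_i-\lambda_i'|\right)}\sup_{H(\tau')=\lambda'}|I'_{d'}(\tau')|.\tag{4.4}$$

**Type $D$.** Begin the word with $(1,\dots,r-2,r-1,r,r-2,\dots,1)$, with coordinates $(a_1,\dots,a_{r-1},b_{r-1},\dots,b_1)$. Continue with the nodes $2,\dots,r$. The recursion ends with $D_2=A_1\times A_1$, for which $\Phi'=0$.

The first formula of (4.1) holds for $2\le i\le r-2$. The same two moves give
$$\vartheta_{r-1}=\frac{1+z_{r-2}}{a_{r-1}}+\frac{z_{r-2}}{z_{r-1}}\vartheta'_r,\qquad\vartheta_r=\frac{1+z_{r-2}}{b_{r-1}}+z_{r-2}z_{r-1}\vartheta_{r-1}'.$$
So (4.3) holds for $i\le r-1$. The last two brackets of (4.2) are replaced by the single bracket
$$a_{r-1}\Big(1+\frac1{z_{r-1}}\Big)+\frac{(1+z_{r-2})(q_{r-1}+q_rz_{r-1})}{a_{r-1}}.$$
For $z$ of any fixed absolute value, Cauchy–Schwarz and (2.3) give
$$\mathbb E_z\,|(1+1/z)(q_{r-1}+q_rz)|^{-1/4}\ll\max(|q_{r-1}|,|q_r|)^{-1/4}.$$
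Thus (4.4) holds with $\ell=\lambda_1+|\lambda_r|$ and with the sum restricted to $2\le i\le r-1$.

### Iteration

Induction on (4.4) and the triangle inequality give
$$I_d(\tau)\ll p^{-\frac14(\lambda_1+\dots+\lambda_j)}\qquad(\text{types }B,C;\ 1\le j\le r),$$
$$I_d(\tau)\ll p^{-\frac14(\lambda_1+\dots+\lambda_j+|\lambda_r|)}\qquad(\text{type }D;\ 1\le j<r).$$

In type $A$, put $n=r+1$ and $\xi=\lambda-\sum d_k\gamma_k^\vee$. The roots $\gamma_k$ attached to $a_i$ and $b_i$ are $e_1-e_{i+1}$ and $e_{i+1}-e_n$. So (4.3) shows that $\xi_i'=\xi_i$ for $2\le i\le n-1$. For $0\le j\le n/2$, the same induction gives $I_d(\tau)\ll p^{-L_j/4}$, where
$$L_j=\sum_{i\le j}(\lambda_i-\lambda_{n+1-i})+\Big|\sum_{j<i\le n-j}(\lambda_i-\xi_i)\Big|.$$
The induction starts from $L_0=0$.

Normalize $\sum\lambda_i=\sum\xi_i=0$, and put $\sigma=\sum_{j<i\le n-j}\xi_i$. Then
$$L_j=\max\big(2\langle\omega_j,\lambda\rangle+\sigma,\ 2\langle\omega_{n-j},\lambda\rangle-\sigma\big).$$
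By Proposition 5(ii) we may permute the coordinates of $\xi$. So we can arrange $\sigma\ge0$ or $\sigma\le0$, as we please.

Put $\kappa_j=1/2$ at every node in type $A$ and at the spin nodes in types $B,D$. Put $\kappa_j=1/4$ at all other nodes. By Proposition 5(i), for every $j$ and $\xi$,
$$J_\xi(\tau)\ll(1+\|\lambda\|+\|\xi\|)^Np^{-\kappa_j\langle\omega_j,\lambda\rangle}.$$
In all cases $\kappa_j\langle\omega_j,\omega_i^\vee\rangle\le r/4$. Proposition 5(iii) therefore gives
$$\mathrm{Kl}(m,m';t_c)\ll(1+\operatorname{ord}MC)^N\,p^{\operatorname{ord}C+\frac r4\operatorname{ord}M-\max_j\kappa_j\operatorname{ord}c_j}.$$
Multiplying over $p\mid C$ proves the first bound of Theorem 1. The second follows because $\sum_j\kappa_j^{-1}\le2h$, so that $\max_j\kappa_j\operatorname{ord}c_j\ge(\operatorname{ord}C)/(2h)$. ∎

## 5. Proof of Theorem 4

For $x=(u,u')\in X_w(t)$ put $\Delta(x)=\max(1,|u_1|,\dots,|u_r|)$.

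**Lemma 6.** *Write $C(t)=p^{Rs}$ with $s\ge0$. For $0<\eta\le1/3$,*
$$\sum_{x\in X_w(t)}\Delta(x)^{-\eta}\ll(1+s)^{N+1}C(t)^{1-\eta/R}.$$

*Proof.* Put $w'=w^{-1}w_0$. The map $(u,u')\mapsto(u,\bar w'^{-1}u'\bar w')$ embeds $X_w(t)$ in $X(t)$ and preserves $\Delta$. So we may assume $w=w_0$.

Let $v=\max_i\operatorname{ord}m_i$. In Proposition 5(iii), replace each index $\xi$ by $w_0\xi$. Then $H(\tau)-w_0\xi$ is independent of $\mu'$, and
$$R\max_kd_k\ge\langle\rho,H(\tau)-w_0\xi\rangle\ge Rs-2\langle\rho,\mu\rangle\ge R(s-v).$$
Proposition 5(i) now gives
$$\mathrm{Kl}(m,m';t)\ll(1+s+v)^NC(t)\,p^{-(s-v)/2}\tag{5.1}$$
uniformly in $m'$. By continuity this also holds for $m'=0$.

Let $0\le k<s$ be an integer. The number of $x$ with $\Delta(x)\le p^k$ is the mean of $\mathrm{Kl}(m,0;t)$ over $m\in(p^kO)^r$. The event $v\ge k+(s-k)/3$ has probability $O(p^{-(s-k)/3})$. Use (2.1) on this event and (5.1) on its complement. This gives
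$$\#\{x:\Delta(x)\le p^k\}\ll(1+s)^NC(t)\,p^{-(s-k)/3}.$$
Sum over $k<s$, and use (2.1) for the points with $\Delta(x)\ge p^s$. ∎

**Lemma 7.** *If $P(y)=Ay+\sum_{j=0}^6B_jy^{-j}$, then $\mathbb E_{y\in O^\times}\psi(P(y))\ll\max(1,|A|)^{-1/21}$.*

*Proof.* Let $p^D=\max(|A|,|B_1|,\dots,|B_6|)$. The case $D\le0$ is trivial. The case $D=1$ follows from Weil's bound when $p\ge7$, and is trivial for smaller $p$.

For $D\ge2$, put $l=\lfloor D/2\rfloor$. Shifting $y$ by $p^{D-l}O$ shows that only those $y$ with $|P'(y)|\le p^{D-l}$ contribute. The polynomial $y^7P'(y)$ has degree at most $7$ and a coefficient of size $\gg p^D$. Factoring it over $\overline{\mathbb Q}_p$ shows that these $y$ lie in at most seven discs of radius $O(p^{-l/7})$. Finally, $l\ge D/3$. ∎

An element $g\in T(O)$ acts on $X_w(t)$ by conjugating $u$ by $g$ and $u'$ by $\bar w^{-1}g\bar w$. For $g=\omega_i^\vee(y)$, this multiplies $u_i$ by $y$ and fixes the other $u_j$. It multiplies $u_j'$ by $y^{\langle w\alpha_j,\omega_i^\vee\rangle}$. If $u'_j\ne0$ then $w\alpha_j<0$, so this exponent lies in $[-6,0]$.

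Average over each orbit and apply Lemma 7, choosing $i$ with $|u_i|$ maximal. We get
$$\mathrm{Kl}_w(m,m';t)\ll\max_i|m_i|^{-1/21}\sum_{x\in X_w(t)}\Delta(x)^{-1/21}.$$
Lemma 6 now gives Theorem 4. ∎

## 6. Proof of Theorem 2

In this section $p$ is fixed and large, and constants may depend on it. Let $K_j$ be the principal congruence subgroup of level $p^j$. Gothic letters denote Lie algebras over $O$. The Killing form is perfect on $\mathfrak g$, and $\exp:p\mathfrak g\to K_1$ is a bijection.

Let $f\in\mathfrak u^-$ be the principal nilpotent element for which $\langle f,Y\rangle$ is the sum of the simple root coordinates of $Y$. Modulo $p$, the only Borel subalgebra containing $f$ is $\mathfrak b^-$, and $\operatorname{ad}f$ is injective on $\mathfrak u$.

For $k\ge3$ define
$$\Gamma=(B^-\cap K_1)K_{k-1}=\exp(p\mathfrak b^-+p^{k-1}\mathfrak g),\qquad\theta(\exp Y)=\psi(-p^{-k}\langle f,Y\rangle).$$
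The group $K_{k-1}/K_k$ is central in $K_1/K_k$, and $f$ annihilates $\mathfrak b^-$. Hence $\theta$ is a character of $\Gamma$, trivial on $B^-\cap K_1$.

**Lemma 8.** *If $u\in U$ and $\theta(g)=\theta(u^{-1}gu)$ for all $g\in\Gamma\cap u\Gamma u^{-1}$, then $u\in\Gamma$.*

*Proof.* Duality of lattices gives $Z,Z'\in f+p\mathfrak u^-+p^{k-1}\mathfrak g$ with $Z=\operatorname{Ad}(u)Z'$.

Write $u=k_1\nu(p)k_2$ with $k_1,k_2\in K$ and $\nu$ dominant. Let $P\supset B^-$ be the parabolic subgroup defined by $\nu$. The reduction of $\operatorname{Ad}(k_1)^{-1}Z$ lies in $\operatorname{Lie}P$. So, modulo $p$, the Lie algebra of $k_1Pk_1^{-1}$ contains $f$, and hence contains $\mathfrak b^-$. Therefore $k_1\bmod p$ lies in $P$. After moving a Levi factor into $k_2$, we may assume that $k_1\bmod p$ lies in $U^-$.

Let $\tilde\alpha$ be the highest root, and let $e_-$ be the root vector for $-\tilde\alpha$. The vector
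$$\operatorname{Ad}(u)\operatorname{Ad}(k_2)^{-1}e_-=p^{-\langle\tilde\alpha,\nu\rangle}\operatorname{Ad}(k_1)e_-$$
has $e_-$-coordinate of absolute value $p^{\langle\tilde\alpha,\nu\rangle}$. But $\operatorname{Ad}(u)$ does not change this coordinate, so it is integral. Thus $\nu=0$ and $u\in U(O)$.

Modulo $p$, the element $u$ centralizes $f$ and so lies in $B^-\cap U=1$. Suppose $u=\exp(p^jY)$ with $Y\in\mathfrak u$ and $1\le j\le k-2$. Then $Z-Z'\equiv p^j[Y,f]\pmod{p^{j+1}}$. So modulo $p$ the element $[Y,f]$ lies in both $\mathfrak u^-$ and $\mathfrak t+\mathfrak u$. It therefore vanishes modulo $p$, and so does $Y$. Hence $u\in K_{k-1}$. ∎

Put $z=\rho^\vee(p^k)$ and $\Gamma'=z^{-1}\Gamma z$, and let $\theta'$ be the transported character. Then
$$\Gamma'=(\Gamma'\cap U)(\Gamma'\cap B^-).$$
The second factor lies in $K$. On the first factor $\theta'=\psi^{-1}$.

Let $\mathcal W_0$ be the function supported on $UK$ with $\mathcal W_0(ug)=\psi(u)^{-1}$ for $g\in K$. Put $\mathcal W_k=\mathcal W_0\cdot1_{U\Gamma'}$. This function transforms by $\theta'$ under right translation by $\Gamma'$.

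Use the invariant measure $C(t)^{-2}du\,dt$ on $U\backslash G$ in the coordinates $t\bar w_0u$, with $\operatorname{vol}T(O)=1$. Write $u\cdot\mathcal W$ for a right translate. For $\mathcal W\in\{\mathcal W_0,\mathcal W_k\}$ define
$$\Omega_{\mathcal W}(t)=\int_U\mathcal W(t\bar w_0u)\psi(u)\,du,\qquad \mathcal B_l(\mathcal W)=\int_{U_l}\langle u\cdot\mathcal W,\mathcal W_k\rangle\,\psi(u)\,du.$$
Thus $\Omega_{\mathcal W_0}(t)=\mathrm{Kl}(\mathbf1,\mathbf1;t)$. We evaluate $\lim_l\mathcal B_l$ in two ways.

**First evaluation.** Suppose $U_l\supset\Gamma'\cap U$. Since $\mathcal W$ is invariant under $\Gamma'\cap B^-$, replacing it by its $(\Gamma',\theta')$-projection does not change $\mathcal B_l$. The matrix coefficient then transforms by $\theta'$ on both sides. By Lemma 8 it vanishes on $U\setminus\Gamma'$. So for both choices of $\mathcal W$,
$$\mathcal B_l(\mathcal W)=\operatorname{vol}(\Gamma'\cap U)\,\|\mathcal W_k\|^2=(p-1)^{-r}p^{-kN}=:V_k.\tag{6.1}$$
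Here we used that $\operatorname{vol}(\Gamma\cap U)\operatorname{vol}(\Gamma\cap U^-)=p^{-kN}$ is unchanged by conjugation by $z$.

**Second evaluation.** Unfolding gives
$$\mathcal B_l(\mathcal W)=\int_T\iint_{\tilde u^{-1}u\in U_l}\mathcal W(t\bar w_0u)\psi(u)\,\overline{\mathcal W_k(t\bar w_0\tilde u)\psi(\tilde u)}\,du\,d\tilde u\,\frac{dt}{C(t)^2}.$$
On each coset of $T(O)$ the integrand has compact support, so the condition $\tilde u^{-1}u\in U_l$ is vacuous for large $l$. To pass to the limit, we need a summable bound for these cosets that is uniform in $l$.

The inner integral is supported on pairs $x,\tilde x\in X(t)$. Let $v,\tilde v$ be their left unipotent components. Replacing $t$ by $gt$ with $g\in T\cap K_1$ changes the integrand only by conjugating $v$ and $\tilde v$ in the factor $\psi(v)\overline{\psi(\tilde v)}$. Averaging over $g$ therefore removes all pairs except those with $|v_i-\tilde v_i|\le p$ for every $i$.

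Now let $T(O)$ act on $x$ alone. The proportion of its orbit satisfying these inequalities is $O(\Delta(x)^{-1})$. By (2.1) and Lemma 6, the coset contributes
$$O\big((1+\log C(t))^{2N+1}C(t)^{-1/(3R)}\big).$$
This is summable over the cosets. Together with (6.1) we obtain
$$\int_T\Omega_{\mathcal W}(t)\,\overline{\Omega_{\mathcal W_k}(t)}\,\frac{dt}{C(t)^2}=V_k\qquad(\mathcal W=\mathcal W_0,\ \mathcal W_k).\tag{6.2}$$

**Conclusion.** If $\Omega_{\mathcal W_k}(t)\ne0$, then $Ut\bar w_0U$ meets $z^{-1}Kz$. So $X(z^2t)$ is nonempty, and $C(t)\ge p^{kR}$. Applying Cauchy–Schwarz to (6.2) gives
$$\int_{C(t)\ge p^{kR}}\Big|\frac{\mathrm{Kl}(\mathbf1,\mathbf1;t)}{C(t)}\Big|^2dt\ \ge\ (p-1)^{-r}p^{-kN}.$$

Every $t$ that contributes has the form $gt_c$, with $g\in T(O)$ and the $c_i$ powers of $p$. Then $\mathrm{Kl}(\mathbf1,\mathbf1;t)=S_{w_0}(m,\mathbf1;c)$ for integers $m_i$ sufficiently close to the units $\alpha_i(g)$. Under the hypothesis of Theorem 2 with $\delta>0$, the left side is $O(k^rp^{-2\delta kR})$. Letting $k\to\infty$ gives $\delta\le N/(2R)$.

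Finally, let $n_1,\dots,n_r$ be the exponents of $W$. Then $\sum n_i=N$, and
$$2R=\sum n_i(n_i+1)\ge \frac{N^2}r+N=\frac{N(h+2)}2.$$
This proves Theorem 2. ∎

## 7. Proof of Theorem 3

Let $p\ge5$. We use type $B_2$ and the word $(1,2,1,2)$. By (4.2),
$$I_d(\tau)=(1-p^{-1})^4\,\mathbb E_{|z|=p^{d_1-d_3}}\prod_{i=1}^3\mathcal K(A_i,Q_i/A_i),$$
where
$$(A_1,A_2,A_3)=\big(p^{-d_1}(1+1/z),\ p^{-d_2},\ p^{-d_4}\big),$$
$$(Q_1,Q_2,Q_3)=\big(q_1(1+1/z),\ q_2(1+z),\ q_2z\big).$$
Put $\Lambda=d_1+3d_2+2d_3+d_4=\langle\rho,H(\tau)-\xi\rangle$. We shall prove
$$I_d(\tau)\ll p^{-11\Lambda/42}.\tag{7.1}$$
This gives the upper bound in Theorem 3. Indeed, in Proposition 5 we may take each $\xi$ antidominant, so that $\Lambda\ge\langle\rho,H(\tau)\rangle\ge\operatorname{ord}C-2\operatorname{ord}M$.

We recall the classical evaluation of $\mathcal K(A,B)$.

* Unless $|A|=|B|>1$, it equals $1$, $-1/(p-1)$ or $0$, according as $\max(|A|,|B|)$ is at most $1$, equal to $p$, or larger.
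* If $|A|=|B|=p$, it equals $(1-p^{-1})^{-1}p^{-1/2}\,\mathrm{kl}(p^2AB)$, where $\mathrm{kl}$ is the normalized Kloosterman sum modulo $p$.
* If $|A|=|B|=p^D$ with $D\ge2$, Salié's formula gives
$$\mathcal K(A,B)=(1-p^{-1})^{-1}p^{-D/2}\sum_{s^2=AB}\epsilon(s)\psi(2s).\tag{7.2}$$
Here $\epsilon=1$ for even $D$. For odd $D$, $\epsilon(s)$ is a fixed root of unity times the Legendre symbol of $p^Ds$.

### 7.1. Reduction to one variable

Split the range of $z$ into annuli of three kinds, each with a coordinate $v\in O^\times$.

* **I.** $z=p^{-y}v$ with $y\ge0$. If $y=0$ we require $v\not\equiv-1\pmod p$.
* **II.** $z=p^yv$ with $y\ge1$.
* **III.** $z=-1+p^yv$ with $y\ge1$. This annulus has relative measure $O(p^{-y})$.

On each annulus, $D_i=\frac12\max(0,\log|Q_i|)$ is constant. The integrand vanishes unless every $D_i$ is an integer or equals $1/2$. Put
$$F_i=p^{D_i/2}\big(|A_i|p^{-D_i}\big)^{\theta_i}\mathcal K(A_i,Q_i/A_i),\qquad(\theta_1,\theta_2,\theta_3)=\Big(\frac{11}{14},\frac{11}{14},\frac{11}{42}\Big).$$
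Then $F_i\ll1$. If $D_i<1$, then $F_i$ is constant. If $D_i=1/2$, then $F_i\ll p^{-5/14}$.

The difference $\Lambda-\log|A_1^3A_2^3A_3|$ equals $-2y$, $-y$, $3y$ in cases I, II, III respectively. So the annulus contributes
$$\ll p^{-11\Lambda/42+\Theta}\,|\mathbb E_vF_1F_2F_3|,\qquad\Theta=\frac27(D_1+D_2)-\frac5{21}D_3-\beta y,$$
with $\beta=\frac{11}{21},\frac{11}{42},\frac3{14}$ respectively.

Put $D=\min(D_2,D_3)$, and define $E_1,E_2,E$ by this table.

| Case | $E_1$ | $E_2$ | $E$ |
|---|---|---|---|
| I | $D_1-y$ | $D-y$ | $\max(E_1,E_2)$ |
| II | $D_1$ | $D$ | $\max(E_1,E_2)$ |
| III | $D_1$ | $D$ | $\max(E_1,E_2)-y/2$ |

We have $D_2=D_3$ in I, $0\le D_2-D_3\le y/2$ in II, and $0\le D_3-D_2\le y/2$ in III. Since $\frac27+\frac1{21}=\frac13$, it follows in each case that
$$\Theta\le E/3-y/21.\tag{7.3}$$
So (7.1) follows, by summing over $y$, from the estimate
$$\mathbb E_vF_1F_2F_3\ll p^{-E/3}.\tag{7.4}$$
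In proving (7.4) we may assume $E>0$.

### 7.2. The case $D\le1$

In case II the factor $F_2$ is constant, because $Q_2$ varies only by factors in $1+p^yO$ and $\lfloor D_2\rfloor\le y$. Likewise $F_3$ is constant in case III. So in all cases $F_2F_3$ depends only on $v\bmod p$.

Suppose $E_1\ge2$. As $v$ runs over a residue class, each square root of $Q_1$ runs uniformly over a disc of radius $p^{E_1-1}>1$. The mean then vanishes by (7.2).

Otherwise $E\le1$. If some $D_i=1/2$, then (7.4) is immediate. So assume that all $D_i$ are integers and that $\max(E_1,E_2)=1$.

In case III, $D_2=1$ would force $y\ge2$ and $E\le0$. So there the product is a bounded multiple of $\mathrm{kl}(av)$, for some unit $a$.

In the other cases the factors are as follows, up to bounded constants. Here $a,b$ are units, and the two entries are not both $1$.

| Case | $F_1$ | $F_2F_3$ |
|---|---|---|
| I, $y=0$ | $1$ or $\mathrm{kl}(a(1+1/v))$ | $1$ or $\mathrm{kl}(b(1+v))\,\mathrm{kl}(bv)$ |
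| I, $y\ge1$ | a combination of $\psi(\pm a/(pv))$ | $1$ or $\mathrm{kl}(bv)^2$ |
| II | $1$ or $\mathrm{kl}(a/v)$ | $1$ or $\mathrm{kl}(bv)$ |

The means of $\mathrm{kl}(bv)$ and of $\mathrm{kl}(b(1+v))\mathrm{kl}(bv)$ are $O(1/p)$ by orthogonality. This settles case III and all entries with $F_1=1$.

In the remaining entries, $F_1$ comes from sheaves that are totally wild at $v=0$, while $F_2F_3$ comes from a sheaf that is tame there [Ka]. Their tensor products have bounded conductor and no geometrically trivial constituent. Deligne's theorem [De] bounds the mean by $O(p^{-1/2})$.

### 7.3. The case $D\ge2$

Apply (7.2) to $F_2$ and $F_3$, with $s_i^2=Q_i$. Since $s_2^2-s_3^2=q_2$, we may use $\zeta=s_2+s_3$ as the variable:
$$s_2=\tfrac12(\zeta+q_2/\zeta),\qquad s_3=\tfrac12(\zeta-q_2/\zeta),\qquad z=s_3^2/q_2.$$
The range of $\zeta$ consists of at most two pieces $\zeta=\zeta_0+\varrho v$, with a new coordinate $v\in O^\times$. On each piece $|dz/d\zeta|$ is constant.

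* In I, $\zeta_0=0$ and $|\varrho|\in\{p^D,p^{D-y}\}$. For $y=0$ we omit the classes with $\zeta^2/q_2\equiv\pm1\pmod p$.
* In II, $\zeta_0^2=q_2$. In III, $\zeta_0^2=-q_2$. In both cases $|\varrho|=p^D=p^{-y/2}|\zeta_0|$.

Suppose first that $D_1\le1$. Then $F_1$ depends only on $v\bmod p$, and the phase is $2\zeta$. A piece with $|\varrho|\ge p^2$ contributes zero. For any other piece we are in case I with $y\ge1$, the factor $F_1$ is constant, and $|\varrho|=p=p^E$. The mean is then a normalized Gauss or Ramanujan sum, and is $O(p^{-1/2})$.

Now suppose $D_1\ge2$, and apply (7.2) to $F_1$ too. We have $s_1=\sigma s_2/s_3$ with $\sigma^2=q_1$. The phase and its derivative are
$$\phi=2\zeta+2\sigma\frac{\zeta^2+q_2}{\zeta^2-q_2},\qquad\frac{d\phi}{dv}=2\varrho(1-\mathcal R),\qquad\mathcal R=\frac{4\sigma q_2\zeta}{(\zeta^2-q_2)^2}=\frac\sigma{\zeta z}.$$
The amplitude is a constant times the Legendre symbol of a rational function of $v$ of bounded degree. On every piece, $|\varrho|\ge p^{E_2}$ and $|\varrho\mathcal R|=p^{E_1}$.

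Write $\phi=\text{const}+p^{-E'}g(v)$, where $g$ has nonconstant reduction $\bar g$ modulo $p$. Since $\deg\bar g\le3<p$, we have $\bar g'\ne0$. We claim:

> $E'\ge E$. The zeros of $\bar g'$ on the piece have order at most $2$, and they are simple if $y\ge1$.

If $|\mathcal R|\ne1$, there are no zeros and $E'\ge\max(E_1,E_2)$. Suppose then that $|\mathcal R|=1$.

* For $y=0$, the reduction of $\mathcal R$ is $av/(v^2-b)^2$ with $ab\ne0$. A multiple root of $(v^2-b)^2-av$ satisfies $3v^2=-b$. A triple root would also satisfy $3v^2=b$, which is impossible.
* In I with $y\ge1$, the reduction of $\mathcal R$ is $av^{-3}$ or $av$. In II it is $av^{-2}$. All zeros of $1-\bar{\mathcal R}$ are then simple.
* In III, $\mathcal R\equiv\mathcal R(\zeta_0)(1-\varrho v/\zeta_0)\pmod{p^y}$. So $E'\ge D-y/2=E$, and $\bar g'$ is a polynomial of degree at most $1$.

In the first two items $E'=E_1\ge E_2$. This proves the claim.

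If $E'=1$, Weil's bound for mixed sums gives $O(p^{-1/2})$. If $E'\ge2$, we use stationary phase in the form proved in [CZ]. A residue class contributes zero unless $\bar g'$ vanishes there, and it contributes $O(p^{-E'/(j+1)})$ at a zero of order $j$.

This proves (7.4), and hence (7.1). It also proves the stronger estimate
$$\mathbb E_vF_1F_2F_3\ll p^{-E/2}\qquad\text{if }y\ge1\text{ and }D,D_1\ge2.\tag{7.5}$$

### 7.4. The extremal sums

For the sums in Theorem 3 we have $C=p^{42k}$, $\mu=\mu'=0$, and
$$q_1=16p^{-12k},\qquad q_2=-27p^{-12k}.$$
In Proposition 5(iii) take each index antidominant, so that $\Lambda\ge42k$. The terms with $\max_j d_j>24k$ contribute $O(k^4p^{-12k})$ to the $J_\xi$. There are $O(k^4)$ other terms.

By (7.3) and (7.4), the annuli with $y>3k$ contribute $O(p^{-11k-k/7})$ to each term. For $1\le y\le3k$, all $D_i$ are at least $2$ and $E\ge3k$. By (7.5) these annuli contribute $O(p^{-11k-k/2})$.

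The annulus $y=0$ contributes only when $d=(6k,6k,6k,6k)$. This forces $\xi=0$, which occurs only for $w=1$.

Put $\zeta=3p^{-6k}v$. Then $z=-(v+3/v)^2/12$, and $|dz/dv|=1$ on the range of $v$. The two signs of $\sigma$ give complex conjugate integrals, so the contribution is
$$2p^{-9k}\operatorname{Re}\int\psi(p^{-6k}g(v))\,dv,\qquad g(v)=6v-8\,\frac{v^2-3}{v^2+3}.$$
The integral is over units $v$ with $v^2\not\equiv\pm3\pmod p$. We have
$$g(1)=10,\qquad g'(v)=\frac{6(v-1)^2(v^2+2v+9)}{(v^2+3)^2}.$$

Since $p\ge5$, the roots of $v^2+2v+9$ modulo $p$ are simple and different from $1$. They contribute $O(p^{-3k})$ to the integral.

On $1+pO$, a measure-preserving substitution turns $g$ into $10+\frac32x^3$ with $x\in pO$. The shells $|x|>p^{-2k}$ contribute zero. So this class contributes exactly $\psi(10p^{-6k})p^{-2k}$.

Altogether,
$$S_{w_0}=p^{42k}\Big(2\cos(20\pi p^{-6k})\,p^{-11k}+O(k^4p^{-11k-k/7})\Big)\sim2p^{31k}.$$
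This completes the proof of Theorem 3. ∎
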